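\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\bV}{\mathbb V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}

\title{Ceresa cycles and algebraic equivalence\\ on fibrations of curves}
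\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:S\to B$ be a non-isotrivial semistable fibration of curves of genus $g$ whose stable fibres are irreducible. We prove that, if the Ceresa cycle of the very general fibre is torsion modulo algebraic equivalence, then $f$ has slope less than $4$. It follows that $f$ is hyperelliptic when $g\geq 16$. The same holds in every genus when each stable fibre has at most one node. Nothing is assumed on the monodromy or on the endomorphisms of the Jacobians. In particular the Ceresa cycle of the very general fibre of every Kodaira fibration has infinite order in the Griffiths group, so the locus of $M_g$ where it is torsion contains no complete curve. In the last part we apply these results to the second Fujita decomposition and to hyperplane sections of surfaces.
\end{abstract}

\maketitle

\section*{Introduction}

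This paper is about the Ceresa cycles of the fibres of a fibration $f:S\to B$ of complex curves of genus $g\geq2$. A smooth fibre $F$, embedded in its Jacobian, defines the homologically trivial cycle $F-F^-$, whose class modulo algebraic equivalence does not depend on the base point. This class is zero if $F$ is hyperelliptic, and Ceresa \cite{Ce} proved that it has infinite order for a very general curve of genus $g\geq3$. The curves for which it is torsion form a countable union $V_g^{\mathrm{alg}}$ of closed subvarieties of $M_g$ (see \cite{LS}). We say that $f$ is \emph{Ceresa-trivial} if all its smooth fibres lie in $V_g^{\mathrm{alg}}$. When this is not the case, the Ceresa cycle of a very general fibre has infinite order modulo algebraic equivalence.

The basic question is how far $V_g^{\mathrm{alg}}$ is from the hyperelliptic locus. Beauville and Schoen \cite{BS} showed that the two differ. There are even non-hyperelliptic Ceresa-trivial families, such as the Picard curves in genus $3$ (Laga and Shnidman \cite{LS}) and the families of Qiu and Zhang \cite{QZ} in genus $4$ and $5$; see also \cite{Deng}. In the opposite direction, Collino and Pirola \cite{CP} computed the Griffiths infinitesimal invariant of the canonical normal function, and Pirola and Zucconi \cite{PZ} showed that the normal function is non torsion on non-hyperelliptic families with at least $2g-1$ moduli. Further restrictions on its torsion locus are in \cite{GZ} and \cite{KT}. Shnidman and Sweeting \cite{SS} have recently treated, modulo algebraic equivalence, plane curves and a pencil of quartics.

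Our starting point is the work of Pirola and Torelli \cite{PT}, who deal with families having just one modulus. They consider the second Fujita decomposition $f_*\omega_{S/B}=\cU\oplus\cA$ and prove, by means of Massey products, that the normal function is non torsion if the unitary flat summand $\cU$ has infinite monodromy. Two things are left to understand. One is which fibrations, beyond this rather special class, have a non-trivial Ceresa cycle. The other is algebraic equivalence: a non-torsion normal function may take its values in the algebraic part of the intermediate Jacobian, as it does for Picard curves, and this part can be large when the Jacobians have extra endomorphisms. Our main result deals with both points, under an assumption on the singular fibres alone.

\begin{theorem}\label{Thm-Main}
Let $f:S\to B$ be a non-isotrivial semistable fibration of curves of genus $g\geq3$ on a smooth projective curve, with non-hyperelliptic general fibre. Assume that all the stable fibres are irreducible, and that one of the following holds:
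\begin{itemize}
\item[$(i)$] $g\geq16$;
\item[$(ii)$] every stable fibre has at most one node.
\end{itemize}
Then, for all but countably many $b\in B$, the Ceresa cycle of the fibre over $b$ has infinite order modulo algebraic equivalence.
\end{theorem}

The theorem comes from two numerical restrictions on Ceresa-trivial families. The first one needs no assumption on the degenerations.

\begin{theorem}\label{Thm-Smooth}
Let $f:S\to B$ be a Ceresa-trivial family of smooth projective curves of genus $g\geq 2$ on a smooth connected quasi-projective variety. Then $c_1(f_*\omega_{S/B})=0$ in $H^2(B,\bQ)$. In particular no Kodaira fibration is Ceresa-trivial, and $V_g^{\mathrm{alg}}$ contains no complete curve.
\end{theorem}

For the second one, recall that a stable curve is \emph{tree-like} if each of its non-separating nodes lies on a single component. This includes irreducible curves and curves of compact type.

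\begin{theorem}\label{Thm-Slope}
Let $f:S\to B$ be a Ceresa-trivial semistable fibration of curves of genus $g\geq2$ on a smooth projective curve, with tree-like stable fibres. Then
\[
8\deg f_*\omega_{S/B}\ \leq\ \delta_0+4\sum_{1\leq h\leq g/2}h\,\delta_h ,
\]
and the inequality is strict if $\delta_0>0$. In particular, if $f$ is non-isotrivial and its stable fibres are irreducible, then $\omega_{S/B}^2<4\deg f_*\omega_{S/B}$.
\end{theorem}

We also get a counterpart of the criterion of \cite{PT}, in which the monodromy of $\cU$ plays no role.

\begin{corollary}\label{Cor-Fujita}
A non-isotrivial semistable fibration of curves of genus $g\geq2$ with irreducible stable fibres and $\cU\neq0$ is not Ceresa-trivial.
\end{corollary}

The closest earlier results concern the stronger assumption that the normal function is torsion. Morita \cite{Mo} expressed the class $\kappa_1$ as the square of the cohomology class $\mu$ of the Ceresa normal function, and the boundary terms were found by Hain and Reed \cite{HR} and by Zhang \cite{Zh}. On tree-like fibrations their formulas show that a torsion normal function forces equality in Moriwaki's inequality \cite{Mw}. This gives our statements when the generic Hodge group is $\Sp_{2g}$. For other groups it does not, since the algebraic part of $\mu$ contributes to the square.

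The main tool of our proof is a different way of squaring $\mu$, which does not see the algebraic part. We obtain it by averaging the Weil operator over the generic Hodge group (Proposition \ref{Prop-Form}). The new square can still be computed, because the form which defines it satisfies the Bianchi identity. That such forms give quadratic relations for $\mu$ is known from the work of Hain \cite{Ha} and of Kawazumi and Morita \cite{KM} on the Torelli group. The outcome is an exact formula for $\deg f_*\omega_{S/B}$ as a sum of local terms (Proposition \ref{Prop-Formula}), whose signs we control.

The Picard curves show that irreducibility cannot be simply dropped in small genus. We do not decide whether it can be dropped in large genus, nor whether $(i)$ and $(ii)$ are needed, and our method says nothing on the isolated points of $V_g^{\mathrm{alg}}$.

The paper is organized as follows. In Section \ref{Sec-Prel} we fix the preliminaries on Hodge groups and normal functions; in Section \ref{Sec-Form} we construct the bilinear form; in Section \ref{Sec-Local} we study the singular fibres; in Section \ref{Sec-Proof} we prove the main theorems; in Section \ref{Sec-App} we give the applications.

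{\bf Assumptions and notations.} We work over $\bC$, and cohomology has real or complex coefficients unless otherwise stated. A semistable fibration is relatively minimal and has smooth total space. Its \emph{stable fibres} are the fibres of its stable model. At a node $q$ of a stable fibre this model has local equation $xy=t^{m_q}$. We denote by $\delta_0$ the sum of the $m_q$ over the non-separating nodes, and by $\delta_h$ the sum over the nodes which separate the fibre into parts of genera $h$ and $g-h$. We set $\delta=\sum\delta_h$, $\chi_f=\deg f_*\omega_{S/B}$ and $K_f=c_1(\omega_{S/B})$. Then $12\chi_f=K_f^2+\delta$, and $\chi_f>0$ if $f$ is non-isotrivial. A finite base change multiplies all these numbers by its degree and does not change the stable fibres.

\section{Local systems, Hodge groups and normal functions on fibrations of curves}\label{Sec-Prel}

In this section and in the next one $f:S\to B$ is a family of smooth projective curves of genus $g\geq2$ on a smooth connected quasi-projective variety. We assume that it has a section, and we denote by $\sigma$ both the section and its class in $H^2(S)$.

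\subsection{The generic Hodge group}\label{SubSec-Hodge}
Let $\bH$ be the local system with stalks $H_1(F,\bR)$, with the intersection form $(\,,\,)$. We recall some standard facts (see \cite[Proposition 7.5]{De1} and \cite{An}). Outside a countable union of proper analytic subsets of $B$, the Hodge groups of the fibres correspond to each other under parallel transport. We call these points \emph{generic}. We fix one of them, with stalk $H$ and Hodge group $G\subset\Sp(H)$. The group $G$ is connected and reductive. It contains the Weil operator of every fibre, transported to $H$, and a subgroup of finite index of the monodromy group. After a finite \'etale base change \emph{we assume that the whole monodromy group lies in $G$}. Then $G$-stable subspaces and $G$-invariant tensors define local subsystems and flat tensors.

Let $J_0$ be the Weil operator of $H$, with the sign for which $(x,J_0x)>0$ when $x\neq0$, and set $X=iJ_0$. Then $X^2=1$, the circle $\exp(i\bR X)$ lies in $G$, and $X$ lies in the complexified Lie algebra $\fg_\bC\subset\fsp(H_\bC)$.

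Let $V\subset\bigwedge^3H=H_3(\Jac(F),\bR)$ be the real span of the largest rational Hodge substructure having only the types $(-2,-1)$ and $(-1,-2)$. It is $G$-stable, so it defines a subvariation $\bV\subset\bigwedge^3\bH$. Hodge numbers are constant in a variation, hence $\bV$ has the same description at every generic point. If $D_X$ is the derivation of $\bigwedge^3H_\bC$ induced by $X$, the condition on the types says that
\begin{equation}\label{Eq-Level}
D_X^2=1\quad\mbox{on }V_\bC .
\end{equation}

\subsection{The class of the normal function}
For a symplectic subspace $P\subset H$ with symplectic basis $a_j,b_j$ we set $\theta_P=\sum a_j\wedge b_j$, and we write $\theta=\theta_H$. We denote by $\Lambda:\bigwedge^2H\to\bR$ the contraction $\Lambda(x\wedge y)=(x,y)$.

By the Leray spectral sequence $H^1(S,\sigma;f^*\bH)=H^0(B,\mathrm{End}\,\bH)$. Let $k$ be the class corresponding to the identity. It is represented by the differential of the Abel--Jacobi map based at $\sigma$, seen locally on $B$ as a map to the fixed torus $H_1(F,\bR/\bZ)$. In a flat frame we have $k=\sum\phi_jx_j$, with closed $1$-forms $\phi_j$. We write $k^2=\sum\phi_i\wedge\phi_j\otimes x_i\wedge x_j$, and similarly for $k^3$. We define
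\[
\eta=\tfrac12k^2-\theta\,\sigma\in H^2\big(S,f^*{\textstyle\bigwedge^2}\bH\big),\qquad
\mu=\tfrac16f_*(k^3)\in H^1\big(B,{\textstyle\bigwedge^3}\bH\big).
\]
The class $\eta$ vanishes on the fibres, since $\frac12\int_Fk^2=\theta$.

\begin{lemma}\label{Lem-Level}
If $f$ is Ceresa-trivial, then $\mu$ comes from $H^1(B,\bV)$.
\end{lemma}
\begin{proof}
As a real torus, the intermediate Jacobian of $1$-cycles on $\Jac(F)$ is $H_3(\Jac(F),\bR/\bZ)$. The normal function $\nu$ of $F-F^-$ is given by integrating the invariant $3$-forms on a chain with boundary $F-F^-$. When the base point runs along a path $\gamma$, this chain changes by the difference of the chains swept out by $F$ and by $F^-$. Since $-1$ changes the sign of $3$-forms, $\nu$ changes by $\frac13\int_\gamma f_*(k^3)$. So the flat derivative $d\nu$ represents $2\mu$.

By a theorem of Griffiths (see \cite[I, Section 12.2]{Vo}), at a generic point the Abel--Jacobi images of algebraically trivial cycles lie in the subtorus defined by $\bV$. Hence the holomorphic normal function $\bar\nu$ induced on $\bigwedge^3\bH/\bV$ is torsion at all generic points. By Baire's theorem a multiple of $\bar\nu$ vanishes identically. Then $d\bar\nu=0$, that is, $d\nu$ has values in $\bV$.
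\end{proof}

We also need the following well known form of Riemann's theorem on the theta divisor.

\begin{lemma}\label{Lem-Trace}
Modulo $f^*H^2(B)$, the class $\Lambda\eta$ is equal to $D=\frac12K_f-(g-1)\sigma$. Moreover
\begin{equation}\label{Eq-D}
f_*(D^2)=\tfrac14f_*(K_f^2)+g(g-1)f_*(\sigma^2).
\end{equation}
\end{lemma}
\begin{proof}
On $S\times_BS$ consider $\xi=\Delta-\sigma_1-\sigma_2+(k_1,k_2)$, where $\Delta$ is the class of the diagonal and the indices denote pullbacks from the two factors. By the K\"unneth formula $\xi$ vanishes on the fibres. Its Leray component in $H^1(B,R^1f_*\bR)^{\oplus2}$ is detected by the restrictions to $\sigma\times_BS$ and $S\times_B\sigma$. These restrictions are pulled back from $B$, so this component is zero and $\xi$ is pulled back from $B$. Restricting to the diagonal we get $(k,k)\equiv K_f+2\sigma$, which is the first claim since $\Lambda\eta=\frac12(k,k)-g\sigma$. The second follows from $K_f\sigma=-\sigma^2$.
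\end{proof}

\section{An invariant form vanishing on the algebraic part}\label{Sec-Form}

Let $\langle\,,\,\rangle$ be the pairing induced by $(\,,\,)$ on the exterior powers of $H$ through the determinant. We say that a symmetric bilinear form $\ell$ on $\bigwedge^2H_\bC$ satisfies the \emph{Bianchi identity} if
\[
\ell(x\wedge y,z\wedge w)+\ell(y\wedge z,x\wedge w)+\ell(z\wedge x,y\wedge w)=0 .
\]
In this case
\begin{equation}\label{Eq-Bianchi}
\ell(k^2,k^2)=0
\end{equation}
as a differential form, for any $\bH$-valued $1$-form $k$, because a product of three $1$-forms is invariant under cyclic permutations. Let $\partial:\bigwedge^3H\to H\otimes\bigwedge^2H$ be the map
\[
\partial(x\wedge y\wedge z)=x\otimes y\wedge z+y\otimes z\wedge x+z\otimes x\wedge y .
\]
By the Laplace expansion, it is adjoint to the exterior product.

For a $G(\bC)$-conjugate $X'$ of $X$ we set
\[
\ell_{X'}(x\wedge y,z\wedge w)=\langle X'x\wedge X'y,z\wedge w\rangle=(X'x,z)(X'y,w)-(X'x,w)(X'y,z).
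\]

\begin{definition}
We denote by $\Omega$ the projection of $\ell_X$ to the $G$-invariant bilinear forms on $\bigwedge^2H_\bC$, and we define
\[
\ell_0=\langle\,,\,\rangle+3\,\Omega,\qquad \ell=\ell_0+2\,\Lambda\otimes\Lambda .
\]
For a symplectic subspace $P\subset H$ we set $c(P)=-\Omega(\theta_P,\theta_P)$.
\end{definition}

For any conjugate $X'$ and any maximal compact subgroup $K$ of $G(\bC)$ we have
\begin{equation}\label{Eq-Average}
\Omega=\int_K\ell_{\gamma X'\gamma^{-1}}\,d\gamma .
\end{equation}

\begin{proposition}\label{Prop-Form}
The forms above are symmetric and have the following properties.
\begin{itemize}
\item[$(i)$] $\Omega$ and $\ell$ satisfy the Bianchi identity.
\item[$(ii)$] $\Omega(\theta,\cdot)=-\Lambda$. If $\dim P=2h$, then
\[
\ell(\theta_P,\theta_P)=2h^2+h-3c(P),\qquad h-c(P)=(g-h)-c(P^\perp).
\]
In particular $\ell(\theta,\theta)=2g(g-1)$.
\item[$(iii)$] The pairing $(\,,\,)\otimes\ell_0$ on $H\otimes\bigwedge^2H$ vanishes on $\partial V\times\partial V$.
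\end{itemize}
\end{proposition}
\begin{proof}
$(i)$ Since $X'\in\fsp(H_\bC)$, the form $(X'x,z)$ is symmetric in $x,z$. So $\ell_{X'}$ is symmetric, and the six terms of its cyclic sum cancel in pairs. By \eqref{Eq-Average} the same holds for $\Omega$. The cyclic sum of $\langle\,,\,\rangle$ is
\[
-2\big[(x,y)(z,w)+(y,z)(x,w)+(z,x)(y,w)\big],
\]
which is the opposite of that of $2\Lambda\otimes\Lambda$.

$(ii)$ We have $\langle\cdot,\theta\rangle=\Lambda$, and so $\ell_{X'}(x\wedge y,\theta)=(X'x,X'y)=-(x,y)$. The rest follows from $\langle\theta_P,\theta_P\rangle=\Lambda\theta_P=h$ and $\theta_{P^\perp}=\theta-\theta_P$.

$(iii)$ Consider the operator
\[
\tau(x\wedge y\wedge z)=x\wedge X'y\wedge X'z+X'x\wedge y\wedge X'z+X'x\wedge X'y\wedge z .
\]
For $u,v\in\bigwedge^3H_\bC$ adjointness gives
\[
\big((\,,\,)\otimes\langle\,,\,\rangle\big)(\partial u,\partial v)=3\langle u,v\rangle,\qquad
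\big((\,,\,)\otimes\ell_{X'}\big)(\partial u,\partial v)=\langle\tau u,v\rangle .
\]
From $X'^2=1$ we get $D_{X'}^2=3+2\tau$. As $V_\bC$ is $G(\bC)$-stable, \eqref{Eq-Level} holds for $X'$ as well, so $\tau=-1$ on $V_\bC$. We conclude by averaging.
\end{proof}

\begin{proposition}\label{Prop-Square}
Assume that $f$ is Ceresa-trivial.
\begin{itemize}
\item[$(i)$] We have $f_*\ell(\eta,\eta)=2f_*\big((\Lambda\eta)^2\big)$ in $H^2(B)$.
\item[$(ii)$] If $B$ is an affine curve and $\eta_c\in H^2_c(S,f^*\bigwedge^2\bH)$ is any class mapping to $\eta$, then
\[
\int_S\ell(\eta_c,\eta_c)=2\int_S(\Lambda\eta_c)^2 .
\]
\end{itemize}
\end{proposition}
\begin{proof}
We must show that the square with respect to $\ell_0$ is zero.

$(i)$ Since $\eta$ vanishes on the fibres, it has a Leray component $y\in H^1(B,\bH\otimes\bigwedge^2\bH)$, where we identify $R^1f_*\bR$ with $\bH$ by Poincar\'e duality. Up to sign, $y=f_*(k\otimes\eta)$. Now $k\cdot\sigma=0$ and $k\otimes\frac12k^2=\partial(\frac16k^3)$, so $y=\pm\partial\mu$. By Lemma \ref{Lem-Level}, $y$ comes from $H^1(B,\partial\bV)$. The Leray spectral sequence is multiplicative, so $f_*\ell_0(\eta,\eta)$ is, up to sign, the cup square of $y$ with respect to $(\,,\,)\otimes\ell_0$. This is zero by Proposition \ref{Prop-Form}$(iii)$.

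$(ii)$ We use compact supports. Here $H^0_c(B,\cdot)=0$ for local systems, so $\eta_c$ has a component $y_c\in H^1_c(B,\bH\otimes\bigwedge^2\bH)$, which maps to $y$. As before, $\int_S\ell_0(\eta_c,\eta_c)$ is the square of $y_c$ up to sign. Choose a $G$-stable complement of $\partial V$ and write accordingly $y_c=y_1+y_2$, with $y_1\in H^1_c(B,\partial\bV)$. The class $y_2$ maps to zero in ordinary cohomology, so its product with any compactly supported class is zero. The square of $y_1$ is zero by Proposition \ref{Prop-Form}$(iii)$.
\end{proof}

We finish with a criterion for the sign of $c(P)$. By a \emph{positive complex structure} we mean an element $J\in\Sp(H)$ with $J^2=-1$ and $(x,Jx)>0$ for $x\neq0$.

\begin{lemma}\label{Lem-Sign}
Let $P\neq0$ be a subspace of $H$ which is stable under a positive complex structure $J$ normalizing $G$. Then $c(P)>0$.
\end{lemma}
\begin{proof}
Consider the positive hermitian form $(x,J\bar y)$ on $H_\bC$. The adjoint of $\gamma\in G(\bC)$ is $J\bar\gamma^{-1}J^{-1}$, so $G(\bC)$ is self-adjoint. Its unitary elements form a maximal compact subgroup $K$, which is Zariski dense. The circle $\exp(i\bR X)$ is conjugate to a subgroup of $K$, so some conjugate $X_0$ of $X$ is hermitian.

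The symplectic projection $\pi$ onto $P$ is orthogonal, since $P$ is $J$-stable. For a $K$-conjugate $X'$ of $X_0$, the operator $A=\pi X'\pi$ is therefore a hermitian element of $\fsp(P_\bC)$. If $a_j,b_j$ is a symplectic basis of $P$, then
\[
-\ell_{X'}(\theta_P,\theta_P)=-\sum_j(Aa_j,Ab_j)=\sum_j(a_j,A^2b_j)=\tfrac12\tr A^2\geq0 .
\]
By \eqref{Eq-Average} we get $c(P)\geq0$. If $c(P)=0$, then $\pi X'\pi=0$ for all $K$-conjugates of $X_0$, hence for all $G(\bC)$-conjugates, and in particular for $X$. This is impossible, because $(x,Xx)=i(x,J_0x)\neq0$ for $0\neq x\in P$.
\end{proof}

\section{The contribution of the singular fibres}\label{Sec-Local}

Let now $f:S\to B$ be a semistable fibration on a smooth projective curve, with tree-like stable fibres. Let $B^0\subset B$ be the complement of a non-empty finite set containing the critical values, and let $S^0=f^{-1}(B^0)$. We assume that the monodromy lies in $G$, and that there is a section $\sigma$ of the stable model which avoids the nodes. We apply the previous sections to $S^0\to B^0$.

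To each node $q$ of a stable fibre we attach a symplectic subspace $P_q$ of the homology of a nearby smooth fibre.
\begin{itemize}
\item If $q$ is separating, $P_q$ is the homology of the side which does not meet $\sigma$. We denote its dimension by $2h_q$.
\item The vanishing cycles $a_q$ of the non-separating nodes of a tree-like fibre lie in pairwise disjoint one-holed tori, which can be taken disjoint from $\sigma$ and from the other vanishing cycles. We let $P_q=\langle a_q,b_q\rangle$ be the homology of the torus containing $a_q$.
\end{itemize}
We write $\theta_q=\theta_{P_q}$ and $c_q=c(P_q)$.

\subsection{A lifting of $\eta$ with compact support}

\begin{lemma}\label{Lem-Local}
There is a class $\eta_c\in H^2_c(S^0,f^*\bigwedge^2\bH)$ mapping to $\eta$ such that
\[
\int_{S^0}\ell(\eta_c,\eta_c)=\ell(\theta,\theta)\,\sigma^2
+\sum_{q\ \mathrm{non\ sep.}}\frac{m_q}{12}\,\ell(\theta_q,\theta_q)
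+\sum_{q\ \mathrm{sep.}}m_q\,\ell(\theta_q,\theta_q).
\]
\end{lemma}
\begin{proof}
{\bf Step 1: coordinates.} Take a small disc around a point of $B\setminus B^0$, with coordinate $t=\exp 2\pi i(w+ir)$. Over it, the stable model is the union of the necks
\[
\{xy=t^m,\ |x|\leq1,\ |y|\leq1\},\qquad m=m_q,
\]
and of a smoothly trivial bundle whose fibre $F'$ is a surface with boundary. We choose the trivialization so that $\sigma$ is constant and $x,y$ are coordinates on the collars of $F'$. The surface $F'$ has one component $F'_v$ for each component $v$ of the stable fibre.

On a neck we set
\[
u=\frac{\arg x}{2\pi},\qquad u'=-\frac{\arg y}{2\pi}=u-mw,\qquad s=\frac{\log|x|}{\log|t|}\in[0,m].
\]
The complex orientations of the fibre and of the base are $du\wedge ds$ and $dw\wedge dr$. The boundary of $F'$ is oriented by $-du$ at $s=0$ and by $du'$ at $s=m$. For a separating node we let $s=0$ be the side of $\sigma$. We fix a smooth non-decreasing function $\rho(s)$, equal to $0$ near $s=0$ and to $m$ near $s=m$.

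{\bf Step 2: a representative of $\eta$.} The one-holed torus of a non-separating node $q$ is the union of the neck and of a pair of pants in $F'$. On the pants take a closed $1$-form $\alpha_q$ equal to $du$ and to $du'$ near the two ends of the neck, and vanishing near the third boundary circle. On the neck set
\[
\alpha_q=du-d(\rho w),\qquad\beta_q=\frac{d\rho}m ,
\]
and extend these forms by zero elsewhere. They are closed, and we may take for $a_q,b_q$ the dual flat frame of $P_q$. Replacing $w$ by $w+1$ changes $\alpha_q$ into $\alpha_q-m\beta_q$ and acts dually on the frame. So $\alpha_qa_q+\beta_qb_q$ is single valued.

Let $H'$ be the orthogonal complement of these planes $P_q$. The local monodromy is trivial on $H'$. The dual classes are represented by closed forms with compact support in the interior of $F'$, away from the pants and from $\sigma$. They give an $H'$-valued form $k'$, and
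\[
k'+\sum_q(\alpha_qa_q+\beta_qb_q)
\]
represents $k$ over the punctured disc.

Any other representative which vanishes near $\sigma$ differs from this one by the differential of a section which vanishes near $\sigma$. Using a cut-off function we thus find a global representative $k$ on $S^0$, which vanishes on a tubular neighbourhood of $\sigma$ and has the above form over smaller punctured discs. Let $e$ be a Thom form of $\sigma$ supported in this neighbourhood and pulled back from $F'$ over the discs. The class $\eta$ is represented by the form $\eta=\frac12k^2-\theta e$. By \eqref{Eq-Bianchi} and $e\wedge k=0$,
\begin{equation}\label{Eq-Pointwise}
\ell(\eta,\eta)=\ell(\theta,\theta)\,e\wedge e .
\end{equation}
Over a punctured disc, $\eta$ is equal to $\frac12k'^2-\theta e$ on $F'$, to zero on the separating necks, and to
\[
\tfrac1m(du-\rho\,dw)\wedge d\rho\ \theta_q
\]
on the non-separating ones. It takes its values in the span $W$ of $\bigwedge^2H'$ and of the $\theta_q$, on which the local monodromy is trivial.

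{\bf Step 3: a local primitive.} Choose a $W$-valued form $\psi'$ on $F'$, with $d\psi'=\eta$, whose expressions near the ends $s=0$ and $s=m$ of the necks are respectively
\[
\tfrac12\theta_q\,du,\quad-\tfrac12\theta_q\,du'\quad(q\mbox{ non-separating}),\qquad\qquad
\theta_q\,du,\quad\theta_q\,du'\quad(q\mbox{ separating}).
\]
This is possible because, with the orientations of Step 1, these forms have integral $\int_{F'_v}\eta$ on the boundary of each $F'_v$. Let $T_v=\sum m_q\theta_q$, the sum being over the nodes which separate $v$ from $\sigma$. We define
\[
\psi=\begin{cases}
\psi'+T_v\,dw&\mbox{on }F'_v,\\[2pt]
\Big[\big(\frac12-\frac\rho m\big)du+\frac{\rho^2}{2m}dw\Big]\theta_q+T_v\,dw&\mbox{on a non-separating neck attached to }F'_v,\\[4pt]
\theta_q\,du+T_v\,dw&\mbox{on a separating neck whose end $s=0$ is on }F'_v.
\end{cases}
\]
These expressions glue, since $du'=du-m\,dw$, and they satisfy $d\psi=\eta$.

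Let $M$ be the preimage of a circle $r=r_0$, oriented by the fibre followed by $w$. We integrate $\ell(\psi,d\psi)$ on $M$. The form $\ell(\psi',d\psi')$ is zero, as it comes from a surface. A non-separating neck contributes, apart from the term in $T_v$,
\[
\ell(\theta_q,\theta_q)\int\frac{\rho(m-\rho)}{2m^2}\,du\wedge d\rho\wedge dw=\frac m{12}\,\ell(\theta_q,\theta_q).
\]
The terms $T_v\,dw$ contribute $m_q\ell(\theta_q,\theta_q)$ for each separating node, because the integral of $\eta$ on the part of the fibre beyond $q$ is $\theta_q$. So $\int_M\ell(\psi,d\psi)$ is the part of the two sums in the statement which comes from the given fibre.

{\bf Step 4: conclusion.} Let $\phi(r)$ be a function equal to $1$ near $r_0$ and to $0$ for large $r$. We define $\eta_c=d(\phi\psi)$ on each of the regions $r\geq r_0$, and $\eta_c=\eta$ elsewhere. This is a closed form with compact support, cohomologous to $\eta$. The oriented boundary of the region $r\geq r_0$ is $M$, so by Stokes' theorem the region contributes $\int_M\ell(\psi,d\psi)$ to $\int\ell(\eta_c,\eta_c)$. The rest of $S^0$ contributes $\ell(\theta,\theta)\sigma^2$, by \eqref{Eq-Pointwise} and because $e\wedge e=0$ over the discs.
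\end{proof}

\subsection{The sign of the local terms}

\begin{lemma}\label{Lem-Signs}
\begin{itemize}
\item[$(i)$] If $q$ is separating, then $c(P_q)\geq0$ and $c(P_q^\perp)\geq0$.
\item[$(ii)$] If $q$ is non-separating, then $c_q>0$.
\item[$(iii)$] If $q$ is the only non-separating node of its stable fibre, then $c_q\geq\frac3{2g+1}$.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ Let $P$ be either of the two subspaces. Take a symplectic basis adapted to the components, with the non-separating vanishing cycles among the $a$-cycles. We split it into a basis $(a',b')$ of $P$ and a basis $(a'',b'')$ of $P^\perp$. Let $R+iI$ be the period matrix of the fibre over $t$, and let $t\to0$ along a ray. The normalized differentials of each side tend to zero on the other one. So the blocks $R_{12}$ and $I_{12}$ tend to zero, while $R$ and $I_{22}^{-1}$ stay bounded (see \cite[Chapter III]{Fay}).

The Weil operator $J_t\in G$ is given on the column of the $a$-cycles by $J_ta=I^{-1}(b-Ra)$. Hence the $J_t$-stable subspace $P_t=\langle a',J_ta'\rangle$ is spanned by $a'$ and by
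\[
b'-R_{12}a''-I_{12}I_{22}^{-1}(b''-R_{22}a''),
\]
and it tends to $P$. By Lemma \ref{Lem-Sign} we have $c(P_t)>0$, so $c(P)\geq0$.

$(ii)$ The logarithm of the local monodromy lies in $\fg$. Up to sign it is
\[
N(x)=\sum_pm_p(a_p,x)\,a_p ,
\]
where $p$ runs over the non-separating nodes of the fibre. Complete it to an $\fsl_2$-triple $(N,Y,N^+)$ in $\fg$, with $[Y,N]=-2N$ and $[N^+,N]=Y$. Since $N^2=0$, the eigenspaces of $Y$ are $H_{-1}$, $H_0$, $H_1$, and we have $H_{-1}=\mathrm{Im}\,N$ and $H_{-1}\oplus H_0=\ker N$. Let $b_q^+$ be the component of $b_q$ in $H_1$. Then $Nb_q^+=m_qa_q$, and $\exp(sY)\theta_q$ tends to $a_q\wedge b_q^+$ as $s\to+\infty$. By the invariance of $\Omega$,
\begin{equation}\label{Eq-Limit}
c_q=-\Omega(a_q\wedge b_q^+,\,a_q\wedge b_q^+).
\end{equation}

By a theorem of Mostow \cite[Theorem 1.9]{BH}, the members of a chain of reductive real algebraic linear groups are simultaneously self-adjoint for some scalar product. So there is a Cartan involution of $\Sp(H)$ which preserves $G$ and the triple's copy of $\fsl_2$. It is the conjugation by a positive complex structure $J$. After conjugating $J$ by an element of the corresponding $\mathrm{SL}_2(\bR)$, we may assume $JYJ^{-1}=-Y$ and $JNJ^{-1}=-N^+$.

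Then $JN$ preserves $H_1$, and there $(JN)^2=N^+N=1$. It is also symmetric and definite for the scalar product $(x,Jy)$, since $(x,J\,JNy)=-(x,Ny)=\sum_pm_p(a_p,x)(a_p,y)$. Hence $JN=1$ on $H_1$. So $m_qJa_q=b_q^+$, the plane $\langle a_q,b_q^+\rangle$ is $J$-stable, and Lemma \ref{Lem-Sign} applies.

$(iii)$ We work over $\bC$. Now $N$ has rank one. In a decomposition of $H_\bC$ into irreducible $\fg_\bC$-modules, $N$ is therefore non-zero on exactly one summand $Q$, which contains $a_q$. We have $Q^\perp\subset\ker N$, so $Q\not\subset Q^\perp$ and $Q$ is symplectic. Let $2n$ be its dimension.

The ideal $\fg_1$ of $\fg_\bC$ spanned by the conjugates of $N$ kills $Q^\perp$. The $\fg_1$-module $Q$ is isotypic, hence irreducible because $N$ has rank one. An irreducible subalgebra of $\fsp(Q)$ generated by operators $x\mapsto(a,x)a$ is the whole of $\fsp(Q)$, by the lemma of Kazhdan and Margulis \cite[Lemme 5.11]{De2}. So $\fg_1=\fsp(Q)$.

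The restriction of $\Omega$ to $\bigwedge^2Q$ is then $\Sp(Q)$-invariant, so it is a combination of $\langle\,,\,\rangle$ and $\Lambda\otimes\Lambda$. It satisfies the Bianchi identity, and $\Omega(\theta_Q,\theta_Q)=-n$ because all the conjugates of $X$ preserve $Q$. Therefore
\[
\Omega=-\frac1{2n+1}\big(\langle\,,\,\rangle+2\Lambda\otimes\Lambda\big)\quad\mbox{on }{\textstyle\bigwedge^2}Q .
\]
Formula \eqref{Eq-Limit} holds for complex triples too. Taking the triple in $\fsp(Q)$ we have $b_q^+\in Q$, and we get $c_q=\frac3{2n+1}\geq\frac3{2g+1}$.
\end{proof}

\section{Proof of the main theorems}\label{Sec-Proof}

\subsection*{Proof of Theorem \ref{Thm-Smooth}}
Pullbacks by finite \'etale covers and by $f$ itself are injective on rational cohomology. So we may assume that $f$ has a section and that the monodromy lies in $G$. By \eqref{Eq-Bianchi}, by $k\cdot\sigma=0$ and by Proposition \ref{Prop-Form}$(ii)$,
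\[
f_*\ell(\eta,\eta)=2g(g-1)f_*(\sigma^2).
\]
On the other hand $D$ has degree zero on the fibres, so Proposition \ref{Prop-Square}$(i)$ and Lemma \ref{Lem-Trace} give
\[
f_*\ell(\eta,\eta)=2f_*(D^2)=\tfrac12f_*(K_f^2)+2g(g-1)f_*(\sigma^2).
\]
Hence $12\,c_1(f_*\omega_{S/B})=f_*(K_f^2)=0$. A Kodaira fibration has $\chi_f>0$, and every complete curve in $M_g$ is the image of the base of a Kodaira fibration. This proves the last claims.\qed

\subsection*{Proof of Theorem \ref{Thm-Slope}}
We may perform finite base changes. A general hyperplane section of the stable model avoids the nodes and becomes a section after a base change. So we can work under the assumptions of Section \ref{Sec-Local}, where we prove a more precise statement.

\begin{proposition}\label{Prop-Formula}
If $f$ is Ceresa-trivial, then
\[
8\chi_f=\sum_{q\ \mathrm{non\ sep.}}m_q\Big(1-\frac{c_q}3\Big)+4\sum_{q\ \mathrm{sep.}}m_q(h_q-c_q).
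\]
\end{proposition}
\begin{proof}
Let $\eta_c$ be the class of Lemma \ref{Lem-Local}, and consider $\Lambda\eta_c$ as a class on $S$. It has degree zero on all the components of the fibres over $B\setminus B^0$. By Lemma \ref{Lem-Trace} and $H^2(B^0)=0$, it differs from $D=\frac12K_f-(g-1)\sigma$ by a combination of these components.

A separating node $q$ of a stable fibre gives $m_q$ separating nodes $p$ on the fibre of $S$. For each of them let $Z_p$ be the side which does not meet $\sigma$. Then $D\cdot Z_p=h_q-\frac12$. By adjunction, the class
\[
D'=D+\sum_p(D\cdot Z_p)\,Z_p
\]
also has degree zero on every component of every fibre. So $\Lambda\eta_c$ and $D'$ are both orthogonal to their difference, and
\[
(\Lambda\eta_c)^2=D'^2=D\cdot D'=\tfrac14K_f^2+g(g-1)\sigma^2+\sum_{q\ \mathrm{sep.}}m_q\big(h_q-\tfrac12\big)^2 .
\]
By Lemma \ref{Lem-Local} and Proposition \ref{Prop-Form}$(ii)$,
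\[
\int\ell(\eta_c,\eta_c)=2g(g-1)\sigma^2+\sum_{q\ \mathrm{non\ sep.}}\frac{m_q}4(1-c_q)+\sum_{q\ \mathrm{sep.}}m_q(2h_q^2+h_q-3c_q).
\]
By Proposition \ref{Prop-Square}$(ii)$ the second number is twice the first. This gives
\[
K_f^2=\sum_{q\ \mathrm{non\ sep.}}\frac{m_q}2(1-c_q)+\sum_{q\ \mathrm{sep.}}m_q(6h_q-6c_q-1),
\]
and the formula follows from $12\chi_f=K_f^2+\sum_qm_q$.
\end{proof}

For a separating node, Proposition \ref{Prop-Form}$(ii)$ and Lemma \ref{Lem-Signs}$(i)$ give $h_q-c_q\leq\min(h_q,g-h_q)$. For a non-separating one we have $c_q>0$. This proves the inequality of the theorem, and its strictness when $\delta_0>0$.

If $f$ is non-isotrivial with irreducible stable fibres, then $0<8\chi_f\leq\delta_0=\delta$. So $\delta_0>0$, the inequality is strict, and $K_f^2=12\chi_f-\delta<4\chi_f$.\qed

\begin{remark}
If $G=\Sp(H)$, then $c(P)=h(2h+1)/(2g+1)$ when $\dim P=2h$. Proposition \ref{Prop-Formula} becomes
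\[
(8g+4)\chi_f=g\,\delta_0+\sum_{h\geq1}4h(g-h)\delta_h .
\]
This is the case of equality in Moriwaki's inequality, and it agrees with the formula of Cornalba and Harris \cite{CH} for hyperelliptic fibrations.
\end{remark}

\subsection*{Proof of Theorem \ref{Thm-Main}}
We use two known results on a relatively minimal fibration which is not locally trivial and has non-hyperelliptic general fibre.
\begin{itemize}
\item[$(a)$] $K_f^2>\big(4-\frac4g\big)\chi_f$. This is the slope inequality of \cite{Xi} and \cite{CH}, which is strict by Konno \cite[Proposition 2.6]{Ko}.
\item[$(b)$] $K_f^2\geq4\chi_f$ if $g\geq16$, by Lu and Zuo \cite{LZ2}.
\end{itemize}
The set of the $b\in B$ whose fibre is smooth and lies in $V_g^{\mathrm{alg}}$ is either countable or the whole smooth locus. So we assume that $f$ is Ceresa-trivial and look for a contradiction.

In case $(i)$, Theorem \ref{Thm-Slope} contradicts $(b)$.

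In case $(ii)$, after a base change we apply Proposition \ref{Prop-Formula} and Lemma \ref{Lem-Signs}$(iii)$. We get $8\chi_f\leq\frac{2g}{2g+1}\delta$, that is, $\delta\geq(8+\frac4g)\chi_f$. Then $K_f^2\leq(4-\frac4g)\chi_f$, which contradicts $(a)$.\qed

\section{Applications}\label{Sec-App}

\subsection{The unitary summand and the Griffiths group}

\begin{proof}[Proof of Corollary \ref{Cor-Fujita}]
By Theorem \ref{Thm-Slope} it is enough to know that $\cU\neq0$ implies $K_f^2\geq4\chi_f$. If the general fibre is not hyperelliptic, this is a theorem of Barja and Zucconi \cite{BZ}. If it is hyperelliptic, then $\cU$ has finite monodromy by \cite[Theorem A.1]{LZ1} (see also \cite{PT}). After an \'etale base change the relative irregularity is therefore positive, and in this case the inequality is due to Xiao \cite{Xi}.
\end{proof}

The examples which motivated \cite{PT} have reducible fibres, but Theorem \ref{Thm-Slope} still applies to them. For $n\geq5$ prime to $6$, Catanese and Dettweiler \cite{CD} construct $(\bZ/n)^2$-covers $S$ of the quintic del Pezzo surface, with $K_S^2=5(n-2)^2$. They carry a semistable fibration of genus $n-1$ on a curve of genus $\frac{n-1}2$. There are three singular fibres, each consisting of two curves of genus $\frac{n-1}2$ meeting at one point.

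\begin{corollary}
For $n\geq11$, the Ceresa cycle of the very general fibre of these fibrations has infinite order modulo algebraic equivalence.
\end{corollary}
\begin{proof}
We have $K_f^2=5(n-2)^2-4(n-2)(n-3)=n^2-4$ and $\delta=3$, so $12\chi_f=n^2-1$. The inequality of Theorem \ref{Thm-Slope} would read $\frac23(n^2-1)\leq6(n-1)$, that is, $n\leq8$.
\end{proof}

\subsection{Subvarieties of $M_g$ and hyperplane sections}
Theorem \ref{Thm-Main} constrains the non-hyperelliptic components of $V_g^{\mathrm{alg}}$ of every positive dimension.

\begin{corollary}
Let $Z\subset V_g^{\mathrm{alg}}$ be an irreducible closed subvariety of $M_g$ of positive dimension, not contained in the hyperelliptic locus, and let $\overline Z$ be its closure in $\overline M_g$. Then $\overline Z$ contains a divisor consisting of curves which are reducible or have at least two nodes. If $g\geq16$, it contains a divisor consisting of reducible curves.
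\end{corollary}
\begin{proof}
Otherwise a general complete intersection curve in $\overline Z$ avoids the closed set in question. A finite cover of it is the base of a Ceresa-trivial fibration satisfying the assumptions of Theorem \ref{Thm-Main}, a contradiction.
\end{proof}

\begin{corollary}
Let $Y\subset\bP^r$ be a smooth surface whose general hyperplane section is a non-hyperelliptic curve of genus $g\geq3$, with $g>h^1(\mathcal O_Y)$. Then the Ceresa cycle of a very general hyperplane section has infinite order modulo algebraic equivalence.
\end{corollary}
\begin{proof}
Take a general Lefschetz pencil of hyperplane sections, with smooth member $F$. Its vanishing cycles are conjugate up to sign and span the kernel of $H_1(F,\bQ)\to H_1(Y,\bQ)$ (see \cite[II, Chapters 2 and 3]{Vo}). This kernel is non-zero by assumption. So the pencil has singular members, and each of them is irreducible with one node. Blowing up the base points we get a fibration to which Theorem \ref{Thm-Main}$(ii)$ applies.
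\end{proof}

For $Y=\bP^2$ this gives back the statement on very general plane curves of degree at least $4$, which is obtained in \cite{SS} together with finer arithmetic information.

\end{document}
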